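# Global Well-Posedness for the Hartree and Hartree–Fock Equations with Non-Decaying Data in Three Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the time-dependent Hartree and Hartree–Fock equations for a gas filling all of $\mathbb R^3$. For a smooth, short-range, superstable interaction, we prove that every bounded and sufficiently regular state generates a unique global solution, which is the local limit of solutions of finite mass. The data may be large, and need not be close to an equilibrium or have any structure at infinity. The main difficulty is that the mass and the energy are infinite, their localized versions are not monotone, and high frequencies carry energy at unbounded speed. We adapt the *energy modified by virial* argument of Lafontaine and Shakarov, correcting each high-frequency component by a bilinear virial which couples it to the energy of the slower part of the gas.

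## 1. Introduction

This paper concerns the mean-field equation

$$
\begin{cases} i\partial_t u+\Delta u=V_0u+(w*|u|^2)u-\kappa X[u]u,\\ u(0,x)=u_0(x),\qquad x\in\mathbb R^3,\end{cases}\tag{1.1}
$$

for data that do not decay at infinity. The unknown takes values in a separable complex Hilbert space $\mathfrak h$, with norm $|\cdot|$ and scalar product $(\cdot,\cdot)$, antilinear in the first argument. The pair potential $w$ is real, even and Schwartz. The external potential $V_0$ is real and bounded together with all its derivatives. Finally $\kappa\in\{0,1\}$, and

$$X[u](x)f:=\int w(x-y)\,(u(y),f)\,u(y)\,dy,\qquad f\in\mathfrak h .$$

For $\mathfrak h=\mathbb C$ and $\kappa=0$, (1.1) is the Hartree equation of a condensate. In general, the density matrix $\gamma(x,y)=(u(y),u(x))$ solves

$$i\partial_t\gamma=[-\Delta+V_0+w*\rho_\gamma-\kappa K_\gamma,\gamma],$$

where $\rho_\gamma(x)=\gamma(x,x)$ and $K_\gamma$ has kernel $w(x-y)\gamma(x,y)$. This is the Hartree equation for mixed states if $\kappa=0$, and the Hartree–Fock equation if $\kappa=1$. The vector-valued formulation follows de Suzzoni [dS]. The Pauli principle $0\le\gamma\le1$ reads

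$$\int|(f,u(x))|^2dx\le|f|^2\qquad\text{for all }f\in\mathfrak h.\tag{1.2}$$

For finitely many particles, global existence is a classical consequence of the conservation of mass and energy [BDF, Ch]. At positive density both quantities are infinite. The global theory then relies on a stationary reference state, relative to which the energy is finite. See Lewin and Sabin [LeSa] and Chen, Hong and Pavlović [CHP] for homogeneous Fermi gases, Cancès and Stoltz [CS] for crystals, and de Laire [dL] for condensates. Small perturbations of homogeneous states have been shown to scatter, without [CdS] and with [CDSM] the exchange term.

Much less is available without a reference state. Dodson, Soffer and Spencer [DSS] raised the problem of general bounded data for nonlinear Schrödinger equations, and solved it on the lattice and for a regularized equation on the line. Global flows for the integrable cubic equation on the line were recently constructed by Klaus [Kl] and by Kotani, Wang, Xu and Zhang [KWXZ]. Data distributed according to a Gibbs measure on the line are treated in [Bo, BS].

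For classical particles, infinite dynamics were constructed by Fritz and Dobrushin [FD] in two dimensions, and by Caglioti, Marchioro and Pulvirenti [CMP] in three dimensions for smooth positive potentials. See [CCMP] for the Vlasov equation. Those proofs follow individual trajectories and bound a maximal velocity, neither of which exists for (1.1). To our knowledge, global existence for (1.1) with general bounded data in three dimensions has remained open.

We settle this question under the usual stability condition of statistical mechanics [Ru]. Let $Q_k=k+[0,1)^3$ for $k\in\mathbb Z^3$.

**Assumption 1.1** (Superstability). There is $c_0>0$ such that, for all $0\le f\in L^1(\mathbb R^3)$,

$$\iint w(x-y)f(x)f(y)\,dx\,dy\ge c_0\sum_k\Big(\int_{Q_k}f\Big)^2 .$$

This holds for instance if $w\ge0$ and $w(0)>0$, or if $\hat w\ge0$ and $\hat w(0)>0$.

A wave of frequency $N$ travels a distance of order $N$ in unit time, which suggests the following spaces.

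**Definition 1.2.** Let $\|f\|_{[L]}:=\sup_{x_0}\|f\|_{L^2(B(x_0,L))}$, and let $f_N$, $N\in\{1,2,4,\dots\}$, be the Littlewood–Paley pieces of $f$. The space $Y^s$ is defined by the norm

$$\|f\|_{Y^s}:=\sum_N N^s\|f_N\|_{[N]}.$$

Write $H^k_{ul}$ for the functions whose derivatives of order at most $k$ have finite norm $\|\cdot\|_{[1]}$. Then $H^5_{ul}\subset Y^{5/2}\subset H^2_{ul}\subset L^\infty$. In particular, every function with bounded derivatives up to order five belongs to $Y^{5/2}$.

**Theorem 1.3.** *Let Assumption 1.1 hold, let $s\ge5/2$ and $u_0\in Y^s$. If $\kappa=1$, assume that $u_0$ satisfies (1.2). Then (1.1) has a unique solution $u\in C([0,\infty),Y^s)$, and it depends continuously on $u_0$. Moreover, there is $C=C(w,V_0)$ such that, for $T\ge1$ and $\sigma:=T+\|u_0\|_{Y^{5/2}}$,*

$$\sup_{0\le t\le T}\Big(\|u(t)\|_{[L]}^2+\|\nabla u(t)\|_{[L]}^2\Big)\le C\sigma^4L^3\qquad\text{for all }L\ge e^{CT\sigma}.\tag{1.3}$$

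Our second result identifies this solution with the thermodynamic limit of the finite-mass dynamics.

**Theorem 1.4.** *Under the same assumptions, $u$ is the only solution of (1.1) in $L^\infty([0,T],H^2_{ul})$. Let $\chi\in C_c^\infty(\mathbb R^3,[0,1])$ equal $1$ on $B(0,1)$, and let $u^r$ be the solution with data $\chi(x/r)u_0$. Then, for $r\ge1$,*

$$\sup_{0\le t\le T}\int_{|x|\le r^{1/5}}|u-u^r|^2dx\le C(u_0,T,\chi)\,r^{-1/20}.$$

Let us describe the proof. Suppose that balls of radius $R$ contain an energy of order $R^3$. To propagate this bound, we must show that little energy reaches frequencies $N\gg R$, since such frequencies bring energy in from far away. The force on a wave is bounded by the local density $n$, and superstability gives only $n\lesssim R^{3/2}$. This pointwise bound is too weak by a factor $R^{1/2}$.

Lafontaine and Shakarov [LaSh] face an energy which is not monotone because of an inhomogeneous damping. They add a multiple of a virial functional to it. The signed terms of the virial absorb the bad term of the energy, and the errors of the virial are absorbed in turn through Young's inequality and the mass law. We follow this scheme at each frequency, with

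$$\mathcal E_N=\int\phi|u_N|^2dx+\eta\sum_\theta I_\theta .$$

Here $\phi$ localizes in space. The functional $I_\theta$ pairs the part of $u_N$ moving in the direction $\theta$ with the energy of the slow part of the gas lying ahead of it. A fast wave overtakes each portion of that energy only once, so $I_\theta$ decreases at the rate $N\int n^2|u_N|^2$, up to errors. The mean force on the wave is then of order $(R^3/N)^{1/2}$, which is at most $N$ precisely when $N\ge R$.

The estimate therefore closes with no room to spare. As in [FD], we conclude by letting $R$ grow geometrically in time. The functional $I_\theta$ is a relative of Glimm's interaction potential [Gl] and of the interaction Morawetz functionals of [CKSTT, PV]. Spatial weights whose width is tied to the frequency appear in [Bo, BS].

We end with some comments. For $\kappa=0$, Theorem 1.3 applies to every finite sum of plane waves, with no smallness or Diophantine condition. It also applies to two Fermi gases at different temperatures, placed in complementary half-spaces and glued by a smooth partition of unity. Data independent of one or two variables give lower-dimensional equations.

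Dimension three is critical for our argument, and we make no claim in higher dimensions. The smoothness of $w$ is also used in an essential way, so Coulomb and contact interactions are not covered. We do not expect (1.3) to be optimal.

### Notations

Implicit constants depend only on $w$, $V_0$ and $s$, unless indicated otherwise. We set $\langle x\rangle=(1+|x|^2)^{1/2}$, $\langle f,g\rangle=\int(f,g)\,dx$, and $\|f\|_\mu^2=\int\mu|f|^2dx$ for a weight $\mu\geq0$. The *spectrum* of a function is the support of its Fourier transform.

The multiplier $P_{\le M}$ has a smooth, real, radial symbol $\psi(\xi/M)$, equal to $1$ for $|\xi|\le M$ and to $0$ for $|\xi|\ge2M$. We put $P_1=P_{\le1}$, $P_N=P_{\le N}-P_{\le N/2}$ and $f_N=P_Nf$. By covering,

$$\|f\|_{[L]}\le\|f\|_{[L']}\lesssim(L'/L)^{3/2}\|f\|_{[L]},\qquad L\le L'.\tag{1.4}$$

## 2. Preliminaries

### 2.1. Weighted estimates and local well-posedness

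A weight $\mu$ is *tempered of order $a$* if $\mu(x)\lesssim\langle x-y\rangle^a\mu(y)$ for all $x,y$. Products and quotients of positive tempered weights are tempered. Minkowski's inequality gives

$$\|k*f\|_\mu\lesssim\|\langle x\rangle^{a/2}k\|_{L^1}\|f\|_\mu .$$

Hence Littlewood–Paley multipliers are uniformly bounded for $\|\cdot\|_\mu$, and Bernstein's inequalities hold. We have $\|\nabla f\|_\mu\lesssim M\|f\|_\mu$ if $f$ has spectrum in $B(0,2M)$, and $\|f-P_{\le M}f\|_\mu\lesssim M^{-1}\|\nabla f\|_\mu$ in general. We use these facts freely.

Fix nonzero real Schwartz functions $\zeta$ on $\mathbb R^3$ and $\zeta_1$ on $\mathbb R$, with spectra in $\{|\xi|\le1/2\}$. Let

$$\varphi:=\langle\cdot\rangle^{-4}*\zeta^2,\qquad\omega:=\langle\cdot\rangle^{-2}*\zeta_1^2.\tag{2.1}$$

Both have spectrum in the unit ball, and $\varphi\sim\langle x\rangle^{-4}$, $|\nabla\varphi|\lesssim\varphi$, $\omega\sim\langle r\rangle^{-2}$. A *window of size $L\ge1$* is a function $\phi=\varphi((\cdot-x_0)/L)$. For $F\ge0$, the suprema over $x_0$ of $\int\phi F$, $\int\phi^2F$ and $\int_{B(x_0,L)}F$ are comparable.

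Let $j[z]:=2\operatorname{Im}(z,\nabla z)$. If $i\partial_tz+\Delta z=F$, then

$$\partial_t|z|^2+\operatorname{div}j[z]=2\operatorname{Im}(z,F).\tag{2.2}$$

If $\|z\|_{H^2_{ul}}\le B$, splitting $z$ at frequency $L^{3/4}$ gives $\|\nabla z\|_\phi\lesssim L^{3/4}(\|z\|_\phi+B)$. Therefore

$$\Big|\int\nabla\phi\cdot j[z]\Big|\lesssim_BL^{-1/4}\big(1+\|z\|_\phi^2\big).\tag{2.3}$$

**Proposition 2.1.** *Let $s\ge5/2$ and $u_0\in Y^s$. Then (1.1) has a unique maximal solution $u\in C([0,T_{\max}),Y^s)$, depending continuously on $u_0$. On bounded time intervals, a bound on $\|u\|_{[1]}$ implies a bound on $\|u\|_{Y^s}$. In particular, $T_{\max}=\infty$ unless $\|u\|_{[1]}$ becomes unbounded in finite time. Condition (1.2) is preserved.*

*Proof.* Let $|t|\le1$. By non-stationary phase, the kernel of $e^{it\Delta}P_{\le2N}$ is $O(N^3(N|x|)^{-4})$ for $|x|\ge20N$. Split $f_N$ into its parts inside and outside $B(x_0,21N)$, and use unitarity on the first. This gives $\|e^{it\Delta}f_N\|_{[N]}\lesssim\|f_N\|_{[N]}$. The kernel is continuous in $t$ with values in $L^1$, so $e^{it\Delta}$ is strongly continuous on $Y^s$.

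For a smooth operator-valued function $G$,

$$\|P_N(Gf_{N'})\|_{[N]}\lesssim\|G\|_{C^k}\|f_{N'}\|_{[N']}.$$

When $N'<N/16$ there is an additional factor $N^{3/2-k}$, since only frequencies $\gtrsim N$ of $G$ contribute. Thus $\|Gf\|_{Y^s}\lesssim\|G\|_{C^k}\|f\|_{Y^s}$ for $k>s+3/2$.

The maps $u\mapsto w*|u|^2$ and $u\mapsto X[u]$ are bounded quadratic maps from $\|\cdot\|_{[1]}$ to $C^k$. The right-hand side of (1.1) is therefore locally Lipschitz on $Y^s$, with norm $\lesssim(1+\|u\|_{[1]}^2)\|u\|_{Y^s}$. The contraction principle and Gronwall's lemma give all claims but the last.

Fix $f\in\mathfrak h$. The function $q=(f,u)$ solves $i\partial_tq+\Delta q=(V_0+w*|u|^2)q-\kappa K_\gamma q$. The kernel of $K_\gamma$ is Hermitian and bounded by $\|u\|_\infty^2|w(x-y)|$. Symmetrizing,

$$|\operatorname{Im}\langle\phi q,K_\gamma q\rangle|\lesssim L^{-1}\|u\|_\infty^2\|q\|_\phi^2 .$$

With (2.2) and (2.3), we get $\frac d{dt}\|q\|_\phi^2\le CL^{-1/4}(1+\|q\|_\phi^2)$ on compact time intervals, with $C$ independent of $L$. Take $x_0=0$ and let $L\to\infty$ to obtain $\|q(t)\|_{L^2}\le\|q(0)\|_{L^2}$. ∎

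From now on, $u$ is this maximal solution, under the assumptions of Theorem 1.3. We write

$$\rho=|u|^2,\qquad U=w*\rho,\qquad A=V_0-\kappa X[u],\qquad V=U+A .$$

Thus $i\partial_tu+\Delta u=Vu$, and $V(t,x)$ is self-adjoint on $\mathfrak h$. If $\kappa=1$, then (1.2) gives $|(f,\partial^\alpha X[u]f)|\le\|\partial^\alpha w\|_\infty|f|^2$. In both cases,

$$\|\partial_x^\alpha A(t,x)\|\lesssim_\alpha1.\tag{2.4}$$

### 2.2. The local density and commutator estimates

Set $\rho_k=\int_{Q_k}\rho$ and

$$n(x):=\Big(1+\sum_k\langle x-k\rangle^{-12}\rho_k^2\Big)^{1/2}.$$

This weight is tempered of order $6$, and $\rho_k\lesssim n(k)$. Consequently, for tempered $\mu$,

$$\|\partial_x^\alpha V\|\lesssim_\alpha n,\qquad\int\mu\rho\lesssim\int\mu n,\qquad\int\mu n\rho\lesssim\int\mu n^2.\tag{2.5}$$

Taylor's formula also gives, for all $M\ge1$,

$$\|V-P_{\le M}V\|+\|\nabla(V-P_{\le M}V)\|\lesssim M^{-10}n.\tag{2.6}$$

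Since $w$ may change sign, we average the potential energy in space.

**Lemma 2.2.** *There is $\ell=\ell(w)\ge1$ with the following property. If $h=c_\ell\langle x/\ell\rangle^{-12}$ with $\int h=1$, then*

$$p:=1+\tfrac12\,h*(\rho U)\sim n^2 .$$

*Proof.* The upper bound follows from $2\rho_k\rho_l\le\rho_k^2+\rho_l^2$. For the lower bound, fix $x$ and let $b(y)=\langle(y-x)/\ell\rangle^{-6}$. As $w$ is even,

$$\int b^2\rho U=\iint w(y-y')\Big[b(y)b(y')+\tfrac12\big(b(y)-b(y')\big)^2\Big]\rho(y)\rho(y')\,dy\,dy'.$$

By Assumption 1.1, the first term is at least $c\sum_kb(k)^2\rho_k^2$, with $c$ independent of $\ell$. Moreover,

$$(b(y)-b(y'))^2\lesssim\ell^{-2}\langle y-y'\rangle^{14}b(y)b(y'),$$

so the second term is $O\big(\ell^{-2}\sum_kb(k)^2\rho_k^2\big)$. It suffices to take $\ell$ large. ∎

The energy density and its truncation are

$$e:=|\nabla u|^2+p,\qquad e_M:=|P_{\le M}\nabla u|^2+p .$$

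Given a window $\phi$, all our error terms will be measured by

$$g_N:=\sum_{N'}\min\Big\{\frac{N'}N,\Big(\frac{N'}N\Big)^5\Big\}\|u_{N'}\|_{\phi n}.$$

For a fixed dyadic $c>0$ with $cN\ge1$, the function $u'=u-P_{\le cN}u$ satisfies the first of the two bounds

$$\|u'\|_{\phi n}+N^{-1}\|\nabla u'\|_{\phi n}\lesssim_cg_N,\qquad\|u\|_{\phi n}+\|\nabla u\|_{\phi n}\lesssim N^5g_N.\tag{2.7}$$

Both follow directly from the definition of $g_N$.

**Lemma 2.3.** *Let $B=b(D/N)$, where $b\in C_c^\infty$ is fixed and constant near the origin. If $\|\nabla G\|\lesssim n$, then*

$$\|[B,G]f\|_{\phi/n}\lesssim N^{-1}\|f\|_{\phi n}.$$

*Moreover, $\|[B,V]u\|_{\phi/n}\lesssim N^{-1}g_N$.*

*Proof.* The first bound follows from the kernel of $B$ and the estimate $\|G(x)-G(y)\|\lesssim|x-y|\langle x-y\rangle^6n(x)$.

For the second, choose $c$ so that $b$ is constant on $B(0,8c)$. If $N'\ge cN$, apply the first bound to $u_{N'}$. If $N'<cN$, then $[B,P_{\le cN}V]u_{N'}=0$. By (2.6), the contribution of $u_{N'}$ is then $\lesssim N^{-10}\|u_{N'}\|_{\phi n}$. Summing over $N'$ gives the result. ∎

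### 2.3. Evolution of the mass and the energy

We have $u\in C(H^2_{ul})\cap C^1(H^0_{ul})$ in time, and all weights below are integrable. This justifies the computations that follow.

Apply (2.2) to $u_N$, and use Lemma 2.3 and the self-adjointness of $V$. For a window of size $L$, we obtain

$$\Big|\frac d{dt}\|u_N\|_\phi^2\Big|\lesssim\frac NL\|u_N\|_\phi^2+\frac{g_N^2}N.\tag{2.8}$$

**Proposition 2.4.** *Let $\phi$ be a window and $M\ge2^7$ be dyadic. Let $W$ be real with spectrum in $\{|\xi|\le2\}$. Assume that $|\nabla W|\le\Gamma$ and $|W|+\Gamma\le m\phi$, where $m>0$ and $\Gamma$ is tempered of order $6$. Then*

$$\int W\partial_te_M=\int\nabla W\cdot j[P_{\le M}\nabla u]+O\Big(\int(\Gamma n+m\phi)|u||\nabla u|+mMg_M^2\Big).\tag{2.9}$$

*Proof.* Write $P=P_{\le M}$, $v=\nabla u$ and $j=j[u]$.

*Potential energy.* Let $\tilde W=h*W$. Since $\partial_t\rho=-\operatorname{div}j$,

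$$\int W\partial_tp=\int j\cdot\nabla\Phi,\qquad\Phi=\tfrac12\tilde WU+\tfrac12w*(\tilde W\rho).$$

We compute

$$\nabla\Phi=\tilde W\nabla U+\tfrac12U\nabla\tilde W+\tfrac12\int\nabla w(x-y)\big(\tilde W(y)-\tilde W(x)\big)\rho(y)\,dy .$$

We have $|W(x)-W(y)|\lesssim\langle x-y\rangle^7\Gamma(x)$, and $\langle x\rangle^7h$ is integrable. Hence $|\tilde W-W|+|\nabla\tilde W|\lesssim\Gamma$, and $\nabla\Phi=W\nabla U+O(\Gamma n)$. It follows that

$$\int W\partial_tp=\int Wj\cdot\nabla U+O\Big(\int\Gamma n|u||v|\Big).\tag{2.10}$$

*Kinetic energy.* Apply (2.2) to $Pv$, for which $F=P(Vv+(\nabla V)u)$. We get

$$\int W\partial_t|Pv|^2=\int\nabla W\cdot j[Pv]+2\operatorname{Im}\langle Wv,(\nabla V)u\rangle+2\operatorname{Im}(\mathrm A+\mathrm B),$$

where

$$\mathrm A=\langle WPv,[P,V]v\rangle,\qquad\mathrm B=\langle(PWP-W)v,(\nabla V)u\rangle .$$

By (2.4), the second term equals $-\int Wj\cdot\nabla U+O(m\int\phi|u||v|)$. Its main part cancels that of (2.10).

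It remains to estimate $\mathrm A$ and $\mathrm B$. Let $V^\flat=P_{\le M/64}V$. By (2.6) and the second bound in (2.7), replacing $V$ by $V^\flat$ changes them by $O(mg_M^2)$. Put

$$u'=u-P_{\le M/8}u,\qquad u''=u-P_{\le M/64}u,\qquad v'=\nabla u',\qquad v''=\nabla u''.$$

The symbol of $P$ equals $1$ on $B(0,M)$, so

$$[P,V^\flat]v=[P,V^\flat]v',\qquad(PWP-W)v=(PWP-W)v'.$$

Both functions have spectrum in $\{|\xi|\ge3M/32\}$. On the other hand, $WP(v-v'')$ and $(\nabla V^\flat)(u-u'')$ have spectrum in $\{|\xi|\le M/16\}$. The modified terms are therefore equal to

$$\langle WPv'',[P,V^\flat]v'\rangle\qquad\text{and}\qquad\langle(PWP-W)v',(\nabla V^\flat)u''\rangle .$$

By Lemma 2.3 and (2.7), they are bounded by constants times

$$mM^{-1}\|v''\|_{\phi n}\|v'\|_{\phi n}\qquad\text{and}\qquad m\|v'\|_{\phi n}\|u''\|_{\phi n},$$

and both are $\lesssim mMg_M^2$. ∎

Take $W=\phi$ of size $L$ and $\Gamma=C\phi/L$, integrate (2.9) in time, and let $M\to\infty$. Since $u\in C(Y^{5/2})$, we have $g_M=O(M^{-5/2})$ locally uniformly in time. Thus $\int\phi e$ is locally Lipschitz in $t$, and

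$$\Big|\frac d{dt}\int\phi e\Big|\lesssim\frac1L\int\phi\big(|\nabla u||\nabla^2u|+n|u||\nabla u|\big)+\int\phi|u||\nabla u|.\tag{2.11}$$

## 3. Bilinear estimates

In this section we construct the virial functional. Here and in Section 4, we work on an interval $J=[t_0,t_1]\subset[0,T_{\max})$. We fix $\Lambda,R\ge1$ and $0<\tau\le1$ such that

$$t_1-t_0\le\tau,\qquad\Lambda\tau^4\le1,\qquad\sup_{t\in J}\sup_{x_0}\int_{B(x_0,R)}e\le\Lambda R^3.\tag{3.1}$$

No implicit constant depends on these parameters. Set

$$L_N:=\max(R,\tau N),\qquad H_N:=\Lambda L_N^3,\qquad n_*:=\sup_{J\times\mathbb R^3}n .$$

Let $\phi$ be a window of size $L_N$. By (3.1), Lemma 2.2 and (2.5),

$$\int\phi(e+e_M+\rho)\lesssim H_N,\qquad\|u_N\|_\phi^2\lesssim\frac{H_N}{N^2},\qquad n_*^2\lesssim\Lambda R^3.\tag{3.2}$$

For $N\ge2$, use a smooth angular partition of unity to write $u_N=\sum_\theta u_N^\theta$. Here $\theta$ runs over the six signed coordinate vectors, and $u_N^\theta$ has spectrum in $\{\xi\cdot\theta\ge N/4\}$. Let $\Psi(r)=\int_{-\infty}^r\omega$, and define

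$$I_\theta:=\iint\Psi\big((y-x)\cdot\theta\big)\,\phi(x)|u_N^\theta(x)|^2\,\phi(y)e_M(y)\,dx\,dy .$$

**Proposition 3.1.** *There is a dyadic constant $K\geq1$ such that the following holds. If $M:=N/K\ge\max(2^7,n_*^{1/2})$, then on $J$ we have $0\le I_\theta\lesssim H_N\|u_N\|_\phi^2$ and*

$$\frac d{dt}I_\theta+cN\int\phi^2n^2|u_N^\theta|^2\le CH_N\Big(\frac1\tau\|u_N\|_\phi^2+\frac{g_N^2}N\Big).$$

*Proof.* The first claim follows from (3.2). Write $z=u_N^\theta$, $m=\|z\|_\phi^2\lesssim\|u_N\|_\phi^2$ and $P=P_{\le M}$. Define

$$W_1(y)=\phi(y)\int\Psi((y-x)\cdot\theta)\,\phi(x)|z(x)|^2dx,$$

$$W_2(x)=\phi(x)\int\Psi((y-x)\cdot\theta)\,\phi(y)e_M(y)\,dy .$$

Let $\mu_1,\mu_2$ be given by the same formulas with $\omega$ in place of $\Psi$, and set

$$S:=\int\mu_1e_M=\int\mu_2|z|^2 .$$

Restricting to $|x-y|\le1$ and using Lemma 2.2, we find $S\gtrsim\int\phi^2n^2|z|^2$. We have

$$\frac d{dt}I_\theta=\int W_1\partial_te_M+\int W_2\partial_t|z|^2=:\mathrm I+\mathrm{II}.$$

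*The term $\mathrm I$.* The function $W_1$ has spectrum in $\{|\xi|\le2\}$, and

$$|\nabla W_1|\le\Gamma:=\mu_1+Cm\phi/L_N .$$

The weight $\Gamma$ is tempered of order $6$, and $W_1+\Gamma\lesssim m\phi$. Hence Proposition 2.4 applies. Bernstein's inequality gives

$$\int\Gamma|j[P\nabla u]|\lesssim M\int\Gamma e_M .$$

Since $n\le M^2$, we also have

$$n|u||\nabla u|\le M|P\nabla u|^2+Mn\rho+M^{-1}n|\nabla u-P\nabla u|^2 .$$

By (2.5) and (2.7), it follows that

$$\int\Gamma n|u||\nabla u|\lesssim M\int\Gamma e_M+mMg_M^2 .$$

Finally, (3.2) gives $\int\Gamma e_M\le S+CmH_N/L_N$ and $\int\phi|u||\nabla u|\lesssim H_N$. As $M/L_N\le1/\tau$, we obtain

$$\mathrm I\le C_*MS+C\big(\tau^{-1}mH_N+mMg_M^2\big),\tag{3.3}$$

where $C_*$ does not depend on $K$.

*The term $\mathrm{II}$.* We have $W_2\lesssim H_N\phi$ and $\nabla W_2=-\mu_2\theta+O(H_N\phi/L_N)$. By (2.2) and Lemma 2.3,

$$\mathrm{II}\le-\int\mu_2\,\theta\cdot j[z]+CH_N\Big(\frac m\tau+\frac{g_N^2}N\Big).$$

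By (2.1), $\mu_2$ is a superposition, with nonnegative coefficients, of the squares of the functions

$$b(x)=\zeta\Big(\frac{x-x_0}{L_N}-a\Big)\zeta_1(r-x\cdot\theta),\qquad a\in\mathbb R^3,\ r\in\mathbb R .$$

Each $b$ is real and has spectrum in the unit ball. Thus $b^2j[z]=j[bz]$, and $bz\in H^1$ has spectrum in $\{\xi\cdot\theta\ge N/8\}$. Plancherel's theorem gives

$$\int b^2\,\theta\cdot j[z]\ge\frac N4\int b^2|z|^2 .$$

Therefore

$$\mathrm{II}\le-\frac N4S+CH_N\Big(\frac m\tau+\frac{g_N^2}N\Big).\tag{3.4}$$

Fix $K\ge8C_*$. Then $g_M\lesssim g_N$, and $m\lesssim H_N/N^2$ yields $mMg_M^2\lesssim H_Ng_N^2/N$. Adding (3.3) and (3.4) completes the proof. ∎

## 4. Bound on the high frequencies

We now use the virial to control

$$Z_R(t):=\sup_NN^5\|u_N(t)\|_{[L_N]}^2 .$$

**Proposition 4.1.** *Under (3.1), there is $C_1=C_1(w,V_0)$ such that*

$$Z_R(t)\le C_1\big(Z_R(t_0)+\tau\Lambda^2R^6\big),\qquad t\in J .$$

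*Proof.* Let $\phi$ be a window of size $L_N$. If Proposition 3.1 applies to $N$, define the modified functional

$$\mathcal E_N:=\|u_N\|_\phi^2+\eta\sum_\theta I_\theta,\qquad\eta:=H_N^{-1}.$$

Otherwise, set $\mathcal E_N:=\|u_N\|_\phi^2$. In both cases $\mathcal E_N\sim\|u_N\|_\phi^2$. We claim that

$$\frac d{dt}\mathcal E_N+\frac{cN}{H_N}\int\phi^2n^2|u_N|^2\le C\Big(\frac1\tau+\frac{H_N}{N^3}\Big)\|u_N\|_\phi^2+C\frac{g_N^2}N.\tag{4.1}$$

In the first case, this follows from (2.8) and Proposition 3.1. In the second case, (3.2) gives $N^4\lesssim H_N$ and $n^2\lesssim H_N$. Hence $Nn^2/H_N\lesssim H_N/N^3$, and (2.8) alone suffices.

Define

$$m_N(t)=\|u_N(t)\|_{[L_N]}^2,\qquad D_N(t)=\sup_{x_0}\int_{t_0}^t\int_{B(x_0,L_N)}n^2|u_N|^2,$$

$$\mathcal Z(t)=\sup_NN^5\Big(m_N(t)+\frac N{H_N}D_N(t)\Big).$$

The function $\mathcal Z$ is bounded on $J$, because $u\in C(J,Y^{5/2})$ and $N/H_N\le\tau^{-3}$.

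If $L_N=\tau N$, then $H_N/N^3=\Lambda\tau^3\le1/\tau$. If $L_N=R$, then (3.2) gives $N^2H_Nm_N\lesssim\Lambda^2R^6$. Thus, for every $N$,

$$N^5\,\frac{H_N}{N^3}\int_{t_0}^tm_N\lesssim\mathcal F(t):=\frac1\tau\int_{t_0}^t\mathcal Z+\tau\Lambda^2R^6.\tag{4.2}$$

We next absorb $g_N$ into the term produced by the virial. For $0<\varepsilon\le1$, Young's inequality gives

$$\frac nN\le\varepsilon\frac N{H_N}n^2+\frac{H_N}{\varepsilon N^3}.$$

Apply this at the frequency $N'$. Together with (4.2), it yields

$$\sup_{x_0}\int_{t_0}^t\int_{B(x_0,L_{N'})}n|u_{N'}|^2\lesssim(N')^{-4}\big(\varepsilon\mathcal Z(t)+\varepsilon^{-1}\mathcal F(t)\big).$$

Put $r=N'/N$. Since $L_N/L_{N'}\le\max(1,r^{-1})$, passing to a window of size $L_N$ costs at most a factor $C\max(1,r^{-3})$. By Minkowski's inequality,

$$\Big(\int_{t_0}^tg_N^2\Big)^{1/2}\lesssim N^{-2}\big(\varepsilon\mathcal Z(t)+\varepsilon^{-1}\mathcal F(t)\big)^{1/2}\sum_{r\in2^{\mathbb Z}}\min(r,r^5)\max(1,r^{-3/2})\,r^{-2},$$

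and the series converges.

Now integrate (4.1), multiply by $N^5$, and take the supremum over windows and over $N$. We find

$$\mathcal Z(t)\le C\big(Z_R(t_0)+\varepsilon\mathcal Z(t)+\varepsilon^{-1}\mathcal F(t)\big),$$

with $C\ge1$ independent of $\varepsilon$. Choose $\varepsilon=1/(2C)$. As $t-t_0\le\tau$, Gronwall's lemma gives the result. ∎

## 5. Global existence

This section contains the proofs of Theorems 1.3 and 1.4. Fix $T\ge1$ and set

$$\Lambda_0:=\big(T+\|u_0\|_{Y^{5/2}}\big)^4 .$$

We first show that a bound on $Z_R$ makes the energy travel at speed $O(R/\tau)$.

**Lemma 5.1.** *Assume (3.1), and assume that $Z_R\le\Lambda_0R^6\tau^{-3}$ on $J$. Let $\phi$ be a window of size $L\ge R$, and let $\mathcal H=\int\phi e$. Then there is $C_2=C_2(w,V_0)$ such that, on $J$,*

$$\frac{d\mathcal H}{dt}\le C_2\Big(\frac R{\tau L}+\frac1T\Big)\big(\mathcal H+\Lambda_0L^3\big).$$

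*Proof.* We estimate the three terms in (2.11). Let $M=R/\tau$, so that $Z_R\le\Lambda_0R^3M^3$. By (1.4),

$$\|\nabla^2u\|_\phi\lesssim M\|\nabla u\|_\phi+\Big(\frac LR\Big)^{3/2}Z_R^{1/2}\sum_{N>M}N^{-1/2}\lesssim M\big(\mathcal H+\Lambda_0L^3\big)^{1/2}.$$

Next, $n_*^{1/2}\lesssim\Lambda^{1/4}R^{3/4}\le M$. Hence, by (2.5),

$$\int\phi n|u||\nabla u|\le n_*^{1/2}\int\phi\big(n\rho+|\nabla u|^2\big)\lesssim M\mathcal H .$$

Finally, $\int\phi\rho\lesssim\int\phi n\lesssim L^{3/2}\mathcal H^{1/2}$. Therefore

$$\int\phi|u||\nabla u|\lesssim L^{3/4}\mathcal H^{3/4}\le T^{-1}\big(\mathcal H+T^4L^3\big).$$

Since $T^4\le\Lambda_0$, the lemma follows. ∎

*Proof of Theorem 1.3.* For every window of size $L\ge1$, we have $\int\phi e(0)\lesssim\Lambda_0L^3$. We can thus choose $C_3=C_3(w,V_0)\ge2$ so that, with $\Lambda:=C_3\Lambda_0$,

$$\int\phi e(t)\le e^{3C_2}\Big(\int\phi e(0)+\Lambda_0L^3\Big)\quad\Longrightarrow\quad\int_{B(x_0,L)}e(t)\le\tfrac12\Lambda L^3.\tag{5.1}$$

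Let $a\ge2$ be large and $\tau=c\Lambda_0^{-1/4}$ with $c$ small, so that in particular $\Lambda\tau^4\le1$. The constants $a$ and $c$ are fixed below and depend only on $w,V_0$. Set

$$R_k=a^k,\qquad J_k=[k\tau,(k+1)\tau]\cap[0,T]\cap[0,T_{\max}).$$

We prove by induction on $k$ that, on $J_k$,

$$\text{(i)}\quad\sup_{x_0}\int_{B(x_0,R_k)}e\le\Lambda R_k^3,\qquad\qquad\text{(ii)}\quad Z_{R_k}\le\Lambda_0R_k^6\tau^{-3}.$$

Assume both bounds on $J_0,\dots,J_{k-1}$, and suppose that $J_k$ is not empty. Apply Lemma 5.1 on each earlier interval, always with the same window of size $L=R_k$. The total exponent in Gronwall's lemma is at most

$$C_2\Big(\sum_{l\le k}\frac{R_l}{R_k}+1\Big)\le3C_2.\tag{5.2}$$

By (5.1), (i) holds at time $k\tau$ with $\Lambda/2$ in place of $\Lambda$.

Suppose now that (i) holds on $[k\tau,t]\subset J_k$. If $k\ge1$, then (1.4) and the induction hypothesis give

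$$Z_{R_k}(k\tau)\lesssim a^3Z_{R_{k-1}}(k\tau)\le a^{-3}\Lambda_0R_k^6\tau^{-3}.$$

If $k=0$, then $L_N\le N$, and so $Z_{R_0}(0)\le\|u_0\|_{Y^{5/2}}^2\le\Lambda_0$. In both cases, Proposition 4.1 shows that, on $[k\tau,t]$,

$$Z_{R_k}\le C_1\big(Ca^{-3}+c^3+C_3^2c^4\big)\Lambda_0R_k^6\tau^{-3}.$$

We fix $a$ and $c$ so that the prefactor is at most $1$. Then (ii) holds on $[k\tau,t]$, and Lemma 5.1 applies on this interval as well. The exponent is still bounded by (5.2). Hence (i) holds on $[k\tau,t]$ with $\Lambda/2$ in place of $\Lambda$.

The left-hand side of (i) is continuous in time. A continuity argument therefore gives (i) and (ii) on all of $J_k$, which closes the induction.

Since $k\le T/\tau$, we have $R_k\le\exp(CT\Lambda_0^{1/4})$. By (i) and (2.5), $\|u\|_{[1]}$ is bounded on $[0,T]\cap[0,T_{\max})$. As $T$ is arbitrary, Proposition 2.1 gives $T_{\max}=\infty$. The estimate (1.3) follows from (i) by covering. ∎

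*Proof of Theorem 1.4.* Let $u,\tilde u$ be two solutions bounded by $B$ in $L^\infty([0,T],H^2_{ul})$, and let $d=u-\tilde u$. Both solutions are bounded functions, so

$$|i\partial_td+\Delta d|\lesssim_B|d|+|w|*|d| .$$

Let $\phi$ be the window of size $L$ centered at the origin. By (2.2), (2.3) and Gronwall's lemma,

$$\sup_{0\le t\le T}\|d(t)\|_\phi^2\lesssim_{B,T}\|d(0)\|_\phi^2+L^{-1/4}.\tag{5.3}$$

If $d(0)=0$, letting $L\to\infty$ gives $d=0$. This proves uniqueness.

The data $\chi(x/r)u_0$ are bounded in $Y^{5/2}$ uniformly in $r\ge1$, and they satisfy (1.2) whenever $u_0$ does. By (1.3) and Proposition 2.1, the solutions $u^r$ are bounded in $L^\infty([0,T],H^2_{ul})$ uniformly in $r$. For $\tilde u=u^r$, we have

$$\|d(0)\|_\phi^2\lesssim\|u_0\|_\infty^2\,L^4/r .$$

Taking $L=r^{1/5}$ in (5.3) completes the proof. ∎
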